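\documentclass[11pt]{amsart}
\usepackage[margin=1.1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newcommand{\R}{\mathbb R}
\newcommand{\e}{\varepsilon}
\newcommand{\Gam}{\boldsymbol\Gamma}
\newcommand{\m}{\mathfrak m}
\newcommand{\cD}{\mathcal D}
\newcommand{\cK}{\mathcal K}
\newcommand{\cZ}{\mathcal Z}
\newcommand{\cB}{\mathcal B}
\newcommand{\cE}{\mathcal E}
\newcommand{\cO}{\mathcal O}

\title[Compactness and noncompactness]{On conformally invariant equations on locally conformally flat manifolds with large Poincar\'e exponent}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study positive solutions of $P_\alpha u=u^{\frac{n+\alpha}{n-\alpha}}$ on closed locally conformally flat manifolds with positive Yamabe constant, other than the sphere. Qing and Raske proved existence and compactness when $\alpha\ge2$ and the Poincar\'e exponent is less than $\frac{n-\alpha}2$. For $0<\alpha\le4$ we show that compactness holds with no condition on the exponent, and that their condition is necessary and sufficient for existence. For every $\alpha>6$ we show that compactness fails without it: one fixed manifold carries solutions with arbitrarily many bubbles. This covers all GJMS operators of order at least eight.
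\end{abstract}

\maketitle

\section{Introduction}

The scattering theory of Graham and Zworski \cite{GZ} attaches a family of conformally covariant operators $P_\alpha$ of order $\alpha$ to the conformal infinity of a Poincar\'e metric. Here $P_2$ is the conformal Laplacian, $P_4$ is the Paneitz operator, and $P_{2k}$ is the operator of \cite{GJMS}. A closed connected locally conformally flat (LCF) manifold $(M^n,g)$, $n\ge3$, with positive Yamabe constant is the conformal infinity of a hyperbolic quotient $H^{n+1}/\Gamma$, and so carries such a family for $0<\alpha<n$. The positive solutions of
\begin{equation}\label{eq}
P_\alpha u=u^{\frac{n+\alpha}{n-\alpha}}
\end{equation}
give the conformal metrics of constant positive $Q$-curvature of order $\alpha$.

Suppose that $M$ is not conformally the round sphere. Schoen \cite{Sc} showed that for $\alpha=2$ the positive solutions form a compact set. Qing and Raske \cite{QR} obtained compactness and existence for all $\alpha\in[2,n)$, provided that the Poincar\'e exponent $\delta$ of $\Gamma$ satisfies
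\begin{equation}\label{QR}
\delta<\frac{n-\alpha}2 .
\end{equation}
This condition makes the Green function a convergent series of positive terms. Later compactness theorems also rest on a positive Green function. They are due to Li and Xiong \cite{LX} for $P_4$ and, under a positive mass hypothesis, to Mazumdar and Premoselli \cite{MP} and Gong, Kim and Wei \cite{GKW1} for $P_{2k}$. The examples of noncompactness for $P_{2k}$ in \cite{Br,BM,WZ,GKW2} are produced by the Weyl tensor, and need $n\ge2k+17$.

It is natural to ask whether Schoen's theorem holds at every order, with no hypothesis on $\delta$ or on the Green function. It does up to order four.

\begin{theorem}\label{A}
Let $(M^n,g)$ be a closed connected LCF manifold with positive Yamabe constant, not conformally equivalent to the round sphere. Let $0<\alpha\le4$ and $\alpha<n$. Then every positive smooth solution of \eqref{eq} satisfies
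\begin{equation}\label{est}
\|u\|_{C^k(M)}+\|1/u\|_{C^k(M)}\le C(M,g,\alpha,k),
\end{equation}
and such a solution exists if and only if \eqref{QR} holds.
\end{theorem}

Our main result is that it fails at every order above six.

\begin{theorem}\label{B}
Let $\alpha>6$, and let $n$ be the integer with $\alpha+7\le n<\alpha+8$. There are a closed connected LCF manifold $(M^n,g)$, with positive Yamabe constant and infinite fundamental group, and positive smooth solutions $u_N$ of \eqref{eq} on it, such that
\[
\max_M u_N\to\infty,\qquad \min_M u_N\to0,\qquad \int_Mu_N^{\frac{2n}{n-\alpha}}\,dV_g\to\infty .
\]
\end{theorem}

For differential operators this reads as follows.

\begin{theorem}
For each $k\ge4$ there is a closed LCF manifold of dimension $2k+7$ with positive scalar curvature on which the conformal metrics with $Q_{2k}\equiv1$ have unbounded volume.
\end{theorem}

We do not settle the range $4<\alpha\le6$, so $P_6$ is the one GJMS operator for which the question stays open. We also treat only one dimension for each $\alpha$ in Theorem \ref{B}.

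The case $\alpha=4$ of Theorem \ref{A} can also be assembled from known results: compactness from \cite{HY,LX}, and the necessity of \eqref{QR} from \cite{CHY} and a recent theorem of M.~Li \cite{LiM}. For $2<\alpha<4$, Zhang \cite{Zh} proved $\delta\le\frac{n-\alpha}2$ when a single metric has both positive scalar curvature and $Q_\alpha\ge0$. For existence when $\alpha<2$ see \cite{GQ,MN}.

Theorem \ref{B} starts from a fact found in \cite{GMS}: the $Q$-curvature of $H^{k+1}\times S^{n-k-1}$ is positive again when $2<k-\frac{n-\alpha}2<4$. From this we build a nonnegative solution which vanishes on a circle and is degenerate in one direction. We then place $N$ bubbles along the circle. The degeneracy amplifies their effect on the background enough to balance their mutual interaction. The use of the number of bubbles on a ring as the large parameter comes from Wei and Yan \cite{WY}; see also \cite{DMPP}.

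Section 2 describes the operators, and Section 3 proves Theorem \ref{A}. Section 4 contains a gluing lemma. In Section 5 we construct a model whose Green function has the properties we need, and in Section 6 the degenerate solution. Section 7 completes the proof of Theorem \ref{B}.

\section{Conformally covariant operators on Kleinian quotients}

Put $s=\frac{n-\alpha}2$ and $p=\frac{n+\alpha}{n-\alpha}=1+\frac\alpha s$. A density of weight $\sigma$ on $S^n=\R^n\cup\{\infty\}$ transforms under M\"obius maps by $u\mapsto|\gamma'|^\sigma u\circ\gamma$. A distribution of weight $\sigma$ acts on densities of weight $n-\sigma$. The operator $(-\Delta)^{\alpha/2}$ is an equivariant isomorphism from weight $s$ to weight $n-s$. Let $P$ be its positive multiple whose inverse $I$ has kernel $|x-y|^{-2s}$. With $\Gam$ the Gamma function and $c$ denoting positive constants, we have the classical formulas
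\begin{align}
P|x|^{-a}&=c\,\Gam\big(\tfrac{n-\alpha-a}2\big)^{-1}|x|^{-a-\alpha}\qquad(x\ne0,\ 0<a<n),\label{pow}\\
P(h^2+|x|^2)^{-s}&=c\,h^\alpha(h^2+|x|^2)^{s-n}.\label{bub}
\end{align}
The bubble $U=\m(1+|x|^2)^{-s}$ solves $PU=U^p$ for a suitable $\m>0$, and then $\int U^p=\m$. Expansion in spherical harmonics shows that the kernel of $P-pU^{p-1}$ on $S^n$ is spanned by $Z_0=sU+x\cdot\nabla U$ and $Z_i=\partial_iU$.

By a Kleinian group we mean a convex cocompact group $\Gamma$, possibly finite or with torsion, whose ordinary set $\Omega=S^n\setminus\Lambda$ is not empty. Then $M=\Omega/\Gamma$ is a compact orbifold and $\delta=\dim\Lambda<n$. The spectrum of $H^{n+1}/\Gamma$ below $n^2/4$ consists of finitely many eigenvalues. There are none if $\delta\le n/2$, and otherwise the lowest is $\delta(n-\delta)$ \cite{Su1,Su2,MM}. The closed connected LCF manifolds with positive Yamabe constant are exactly the manifolds $\Omega/\Gamma$ with $\Gamma$ acting freely on $\Omega$ and $\delta<\frac{n-2}2$ \cite{SY,Iz,Na}.

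Assume $\delta<n-s$. The sum over $\Gamma$ of the translates of a smooth density of weight $n-s$ converges in $C^\infty(M)$. By duality, a distribution $u$ of weight $s$ on $M$ has an invariant lift $\tilde u$ to $S^n$, which is integrable if $u$ is. Set $Pu=P\tilde u|_\Omega$. Up to a positive factor this is the scattering operator $P_\alpha$ \cite{QR,GMS}. It is self-adjoint and elliptic, and in a M\"obius chart it differs from the Euclidean operator by a smoothing operator. When it is invertible we write $G$ for its inverse and for its Green function. In a chart, $G(x,y)-|x-y|^{-2s}$ is smooth.

\begin{lemma}\label{res}
Let $\Gamma$ be a Kleinian group of $S^k$, extended to $S^n$, $n\ge k$, in the standard way. Let $T\neq0$ be an invariant distribution on $S^n$, supported on $\Lambda$ and acting on densities of weight $\sigma>k/2$. Then $(\sigma+j)(k-\sigma-j)$ is an $L^2$ eigenvalue of $H^{k+1}/\Gamma$ for some integer $j\ge0$.
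\end{lemma}

\begin{proof}
The coordinates normal to $\R^k$ are invariant densities of weight $-1$. Let $j$ be the order of $T$ transverse to $S^k$. For some monomial $q$ of degree $j$ in these coordinates, $\psi\mapsto T(q\psi)$ defines a nonzero invariant distribution on $S^k$ acting on weight $\sigma+j$. Apply it to $\big(h/(h^2+|x-\cdot|^2)\big)^{\sigma+j}$. The result is an invariant eigenfunction on $H^{k+1}$, which is nonzero because the Poisson transform is injective for positive exponents. It is $O(h^{\sigma+j})$ near ordinary points, so it is square integrable on the quotient.
\end{proof}

Taking $k=n$ and $\sigma=n-s>\delta$, we see that an invariant distribution of weight $s$ is the lift of its restriction to $\Omega$. Hence, if $P$ is invertible on $M$, every invariant distribution $T$ of weight $n-s$ on $S^n$ satisfies
\begin{equation}\label{rep}
(IT)|_\Omega=G(T|_\Omega).
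\end{equation}

\section{A priori estimate, existence and nonexistence}

We first extend the theorem of \cite{QR} to $\alpha<2$. We use moving spheres in integral form \cite{CLO,LiY,QR} and deduce a gradient bound as in \cite{LN}.

\begin{theorem}\label{sub}
Let $M$ be as in Theorem \ref{A}, let $0<\alpha<n$, and suppose $\delta<s$. Then \eqref{est} holds and \eqref{eq} has a positive solution.
\end{theorem}

\begin{proof}
If $\Gamma$ is finite, solutions lift to invariant bubbles \cite{CLO,LiY}. There is exactly one, since $\Gamma$ has exactly one fixed point in $H^{n+1}$. So let $\Gamma$ be infinite, with $\infty\in\Lambda$. As $\delta<s$, densities $f$ of weight $n-s$ on $M$ have integrable lifts. Hence $P$ is invertible, $Gf=I\tilde f$, and $G>0$. The lift $v$ of a solution satisfies $v=I(v^p)$.

Let $B_r$, $0<r\le r_0$, be concentric balls with closure in $\Omega$. Let $v_r$ be the Kelvin transform of $v$ in $\partial B_r$. In $B_r$,
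\[
v(x)-v_r(x)=\int_{B_r}k_r(x,y)\,(v^p-v_r^p)(y)\,dy,\qquad 0<k_r\le|x-y|^{-2s}.
\]
With $E_r=\{v>v_r\}\cap B_r$ this gives $\sup(v-v_r)_+\le C(v)|E_r|^{\alpha/n}\sup(v-v_r)_+$. So $v\le v_r$ in $B_r$ whenever $|E_r|$ is small, and in particular for small $r$. If $v\le v_r$, the inequality is strict in $B_r$, because $v_r$ is unbounded near the reflection of $\Lambda$. Then $|E_{r'}|\to0$ as $r'\to r$. It follows that $v\le v_r$ for all $r\le r_0$, and so $\partial_\nu v+sv/r\ge0$ on $\partial B_r$. Since the ball is arbitrary,
\[
|\nabla\log v|\le 2s/\operatorname{dist}(\cdot,\Lambda).
\]
Thus $\max u\le C\min u$. Also $c(\min u)^p\le u\le C(\max u)^p$, since $u=G(u^p)$. This bounds $u$ above and below, and elliptic regularity gives \eqref{est}.

The bounds are uniform for orders between $\alpha$ and $2$, and $G$ is a continuous family of compact operators on $C(M)$. So the Leray--Schauder degree of $u-G(u^p)$ equals its value at order two, which is $-1$ \cite{Sc}.
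\end{proof}

For nonexistence we test against the conformal factor of Nayatani's metric \cite{Na}.

\begin{lemma}\label{nay}
Let $\Gamma$ be Kleinian with $s\le\delta<n-s$. Suppose that $\alpha\le2$, or that $2<\alpha\le4$ and $\delta\le s+1$. Then $Pw\le0$ for some smooth $w>0$ on $M$.
\end{lemma}

\begin{proof}
Let $\mu$ be a Patterson--Sullivan measure. Then $\phi(x)=\int|x-\xi|^{-2\delta}d\mu(\xi)$ is an invariant density of weight $\delta$. Put $t=s/\delta\le1$ and $w=\phi^t$. Given a point of $\Omega$, choose M\"obius coordinates centered there with $\phi(0)=1$ and $\nabla\phi(0)=0$. Then $\phi=\int b_\xi^\delta\,d\mu_0$, where $\mu_0$ is a probability measure, $b_\xi=|\xi|^2/|x-\xi|^2$ and $b_\infty=1$.

Let $\alpha\le2$. By Jensen's inequality $r=w-\int b_\xi^s\,d\mu_0\ge0$, and $r(0)=0$. Since $Pb^s_\xi(0)=0$, we get $Pw(0)=Pr(0)\le0$.

Let $2<\alpha\le4$. By concavity $r=w-1-t(\phi-1)\le0$, and $r=O(|x|^4)$. For $\alpha<4$,
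\[
Pr(0)=c\,\Gam(-\alpha/2)^{-1}\int r(x)|x|^{-n-\alpha}dx\le0 .
\]
For $\alpha=4$, $Pr(0)$ is a positive multiple of the spherical mean of the quartic term of $r$, so again $Pr(0)\le0$. Finally $2\delta<n$ and $1/\Gam(s-\delta)\le0$, so \eqref{pow} gives $P\phi(0)\le0$. Hence $Pw(0)\le0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{A}]
If $\delta<s$, apply Theorem \ref{sub}. Otherwise $s\le\delta<\frac{n-2}2\le s+1$. A positive solution would then give $0<\int wu^p=\int uPw\le0$.
\end{proof}

\section{Connected sums}

Let $\alpha>1$. Let $M_0$ be a finite disjoint union of Kleinian quotients, called pieces, with exponents less than $n-s$. Choose regular points $y_e$, called ports, and disjoint M\"obius charts $\{|x|<3\}$ centered at them. We use a metric which is Euclidean in these charts, and let $\rho$ be the distance to the ports, truncated at $1$. Let $e\mapsto\bar e$ be an involution whose pairs $e\ne\bar e$ join the pieces into a tree.

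Put $\e_e=\ell_e\e$, where $\e$ is small and $\ell_e=\ell_{\bar e}$ ranges over a compact subset of $(0,\infty)$. Remove the balls $|x|<\sqrt{\e_e}$, and glue the chart $e$ to the chart $\bar e$ by $x\mapsto\e_ex/|x|^2$. A port with $e=\bar e$ becomes a mirror. By Klein's combination theorem the result $M_\e$ is the quotient of a Kleinian group $\Gamma_\e$. If $t$ exceeds the exponents of all the pieces, then
\begin{equation}\label{exp}
\delta(\Gamma_\e)\le t\quad\text{for small }\e .
\end{equation}
Indeed, when the Poincar\'e series is summed over reduced words, each passage through a port contributes a factor $O(\e^t)$, and each sum over the group of a piece contributes a bounded factor.

We also regard $M_\e$ as a subset of $M_0$, with indicator function $1_\e$, and we write $P_\e$ for its operator. Let $K_e$ be the pullback of densities from the chart $\bar e$ to the chart $e$. In weight $s$ it is $K_ev=\e_e^s|x|^{-2s}v(\e_ex/|x|^2)$. Fix a radial cutoff $0\le\chi\le1$, equal to $1$ on $B_1$ and supported in $B_2$, and let $\chi_e$ be its copy in the chart $e$. For $v$ of weight $s$ on $M_0$,
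\[
Av=v+\sum_e\chi_eK_ev
\]
is a well defined density on $M_\e$. Define smooth densities $\omega_e$ by $P(\chi_e|x|^{-2s})=\delta_{y_e}+\omega_e$.

\begin{lemma}\label{glue}
Suppose that $|v|\le1$, that $Pv$ is bounded, and that $|\nabla^jv|\le C_j\e^{-j/2}$ on the balls $|x|<\frac12\sqrt{\e_e}$. Then on $M_\e$
\[
P_\e Av=Pv+\sum_e1_{\{|x|<1/2\}}K_ePv+\sum_e\e_e^s\,v(y_{\bar e})\,\omega_e+O(\e^{s+1/2}\rho^{-1}).
\]
On the sphere covering any piece, the lifts of $Av$ and $v$ differ by $O(\e^s)$ in $L^1$.
\end{lemma}

\begin{proof}
The lift $\tilde u$ of $Av$ is invariant under the group of each piece. So it descends to some $\hat u\in L^1(M_0)$, and $P_\e Av=P\hat u$ on $M_\e$. Write $\hat u=v+\sum\chi_eK_e\tilde v+r$. Then $r$ is supported in the balls $|x|\le\e_e$, where it equals $K_e(\tilde u-\tilde v)-v$. A change of variables gives
\[
\|r\|_1\le C\e^{n-s}\|\hat u-v\|_1+C\e^n,\qquad
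\|\chi_eK_e\tilde v-\e_e^sv(y_{\bar e})\chi_e|x|^{-2s}\|_1\le C\e^{s+1/2}.
\]
Hence $\|\hat u-v\|_1\le C\e^s$ and $\|r\|_1\le C\e^n$. Near $M_\e$ we get $|Pr|\le C\e^n\rho^{-n-\alpha}\le C\e^{s+1/2}\rho^{-1}$.

On $\{|x|\ge1/4\}\cup\{\infty\}$ we have $K_e\tilde v=\e_e^sv(y_{\bar e})|x|^{-2s}+O(\e^{s+1/2})$ in every $C^j$. Since $P$ is pseudolocal, $P(\chi_eK_e\tilde v)=\e_e^sv(y_{\bar e})\omega_e+O(\e^{s+1/2})$ outside $B_{1/2}$. Inside $B_{1/2}$, write $\chi K_e\tilde v=K_e\tilde v-(1-\chi)K_e\tilde v$ on the sphere and use $PK_e=K_eP$. This gives the same formula with the extra term $K_ePv$.
\end{proof}

Suppose that $P$ is invertible on $M_0$. For bounded $g$, the density $v=G(1_\e g)$ satisfies the hypotheses up to the factor $C\sup_x\int d(x,y)^{-2s}1_\e|g|\,dy$, and $K_ePv=0$ on $M_\e$. Therefore
\begin{equation}\label{inv}
P_\e AG1_\e=\mathrm{Id}+O(\e^s)\quad\text{on }L^\infty(M_\e).
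\end{equation}
So $P_\e$ is onto and, being self-adjoint, invertible.

\section{A Green potential with a degenerate zero}

From now on $\alpha$ and $n$ are as in Theorem \ref{B}, so that
\[
n\ge14,\qquad 7\le2s<8,\qquad p>5/2 .
\]
Consider $S^6\subset S^{12}\subset S^{n-2}\subset S^n$. Write $x=(x',x'')\in\R^2\times\R^{n-2}$, and let $O(2)$ act on $x'$, with fixed set $S^{n-2}$. All charts centered at fixed points will be equivariant. A Kleinian group of $S^6$ gives three quotients $M^\sharp\subset M'\subset M_1$, of dimensions $12$, $n-2$ and $n$. On $M_1$ we use $P$. On $M'$ we use the operator $P'$ acting on weight $s$, which has order $\alpha-2$. On $M^\sharp$ we use the operator $P^\sharp$ acting on weight $s+2$, which has order $8-2s\in(0,1]$. Section 2 applies to all three, since $\delta<6$.

\begin{theorem}\label{model}
There is a Kleinian group $\Gamma$ of $S^6$ with the following properties.
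\begin{enumerate}
\item[(a)] $s+2<\delta<6$.
\item[(b)] The operators $P$, $P'$ and $P^\sharp$ are invertible.
\item[(c)] There is a smooth $f\ge0$ on $M'$ with $P'f>0$, which vanishes only at one regular point $z\in M^\sharp$. There $f=q_0(x'')+O(|x''|^5)$, where $q_0$ is a quartic form, and both $q_0$ and $\Delta q_0$ are positive definite.
\end{enumerate}
\end{theorem}

\begin{proof}
Write $(y,\xi)\in\R^6\times\R^{n-8}$ and $\theta=\xi/|\xi|$. The metric $|\xi|^{-2}(dy^2+d\xi^2)$ identifies $S^{n-2}\setminus S^6$ with $H^7\times S^{n-9}$. A function $f$ on the product corresponds to the Euclidean density $|\xi|^{-s}f$. On densities independent of some variables, $P'$ acts as a fractional Laplacian in the remaining ones. Since $\Gam(\frac s2-3)>0$, formula \eqref{pow} in $\R^{n-8}$ gives $P'1>0$.

\emph{Step 1: a supersolution on the product.} For $0<T<1$ let
\[
b_h(\xi)=\tfrac12\sum_\pm\big(|\xi|^2\pm2h\sqrt T\,\xi_1+h^2\big)^{3-s}=b_0(\xi)+h^2\hat b(\xi)+O(h^4).
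\]
By \eqref{bub}, $P'b_h>0$ for $h>0$. The function $b_0$ is the fundamental solution of $P'$ in $\R^{n-8}$, and $\hat b$ is a locally integrable combination of its second derivatives. So $P'b_0=P'\hat b=0$ for $\xi\neq0$. Expanding in powers of $T$ and evaluating Beta integrals, we find
\[
\int_0^\infty(b_h-b_0-h^2\hat b)\,h^{s-7}dh=\frac{\Gam(\frac s2-3)\Gam(\frac s2)}{2\,\Gam(s-3)}\,|\xi|^{-s}F(T\theta_1^2),
\]
where $F={}_2F_1(\frac s2,\frac s2-3;\frac12;\cdot)$. Thus $P'F(T\theta_1^2)>0$ on the product.

All Taylor coefficients of $F$ are positive except the linear one. So $F$ is strictly convex on $[0,1)$, and $F(T)\to+\infty$ as $T\to1$ because $s\ge7/2$. In the series for $F(1/2)$ the linear term is $-a$, with $a=\frac s2(3-\frac s2)\ge2$. The next term is at most $a/8$, and each later term is at most half of the one before. Hence $F(1/2)\le1-\frac34a<0$. So $F$ has a negative minimum at some $T_0\in(0,1)$, and
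\[
f_\infty=F(T_0\theta_1^2)-F(T_0)\ge0,\qquad P'f_\infty>0 .
\]
At $\theta=e_1$ the leading term of $f_\infty$ is $c|\theta-e_1|^4$.

\emph{Step 2: funnels.} For every $L$ there is a closed hyperbolic $7$-manifold containing a closed two-sided totally geodesic hypersurface whose $3L$-neighborhood is an embedded collar \cite{GT,Be}. Cut along it, take a component, and attach funnels. This gives $X=H^7/\Gamma$ with $\Gamma$ Kleinian, so $\delta<6$. A cutoff of the constant function shows that the bottom of the spectrum of $X$ tends to $0$ as $L\to\infty$. So (a) holds for large $L$.

Let $t$ be the signed distance to the boundary of the core, positive in the funnels. Put $\beta=s+\alpha-2>6$ and $g(t)=c\int_t^\infty\cosh^{-s}$, with $g(-\infty)=1$. For the single hyperplane $y_1=0$ we have $\sinh t=y_1/|\xi|$, so
\[
|\xi|^{-s}g(t)=c\int_{y_1}^\infty(r^2+|\xi|^2)^{-\frac{s+1}2}dr .
\]
By \eqref{pow} in $\R^{n-7}$, in this case $P'g=c\int_t^\infty\cosh^{-\beta}\ge c\min(1,e^{-\beta t})$.

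Choose $z$ with $t=-2L$ and $\theta=e_1$, where $e_1$ points into $S^{12}$. Let $0\le\varphi\le1$ vanish only at $z$, equal $d(\cdot,z)^4$ near $z$, and equal $1$ outside the unit ball about $z$. Let $\zeta$ be a fixed cutoff function of $t/L$, equal to $0$ for $t\le-L$ and to $1$ for $t\ge-L/2$. For small $\eta>0$ set
\[
f=(1-\zeta)(f_\infty+\eta\varphi)+\zeta g(t).
\]
The formula for $g$ shows that $f$ extends smoothly and positively across $S^6\setminus\Lambda$. Its only zero is $z$, and it has the form required in (c).

To estimate $P'f$, lift to the product. At distance $d\ge1$ the kernel of $P'$ is $O(\cosh^{-\beta}d)$, which is integrable. Consider a point with $t\le-L/4$. Within distance $\sqrt L$ of it, $f$ differs from a fixed convex combination of $f_\infty$ and $1$ by $O(\eta)+o(1)$ in every $C^j$. So $P'f>0$ there, for small $\eta$ and large $L$. At a point with $t\ge-L/4$, let $t_1$ be the signed distance to the nearest boundary hyperplane. Then $f-g(t_1)$ is bounded and supported in $\{t_1\le-L/2\}$. For points at distances $a,a'$ on opposite sides of a hyperplane, with feet at distance $r$, we have $\cosh d\ge\cosh a\cosh a'\cosh r$. Integration gives $P'(f-g(t_1))=o(1)\min(1,e^{-\beta t})$. Hence $P'f>0$ on all of $M'$.

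\emph{Step 3: removing eigenvalues.} If $\psi$ is in the kernel of one of the three operators, that operator maps $\tilde\psi$ to an invariant distribution supported on $\Lambda$. By Lemma \ref{res}, (b) holds if none of the numbers $\sigma(6-\sigma)$, $\sigma\in\{s,s+1,s+2\}$, is an eigenvalue of $X$.

Suppose that $\lambda=\sigma(6-\sigma)$ is one, with eigenfunction $\psi$. In the half-space model $\psi=h^\sigma\psi_0$ near ordinary points, where $\psi_0$ is smooth and not identically zero at $h=0$ \cite{MM,Ma}. Put a mirror of small radius $r$ at a regular ordinary point where $\psi_0\ne0$. The new group is again a Kleinian group of $S^6$, and it satisfies (a). By Lemma \ref{glue} on $M'$, the density $Af$ satisfies (c). The new spectrum is the Neumann spectrum of $X_r=X\setminus H_r$, where $H_r$ is a half-ball. We have
\[
\int_{X_r}(|\nabla\psi|^2-\lambda\psi^2)=-\int_{H_r}(|\nabla\psi|^2-\lambda\psi^2)=-(c+o(1))r^{2\sigma},\qquad c>0 .
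\]
The cross terms with lower eigenfunctions are $O(r^{2\sigma})$. So this quadratic form is negative definite on the span of $\psi$ and the lower eigenfunctions, and the number of eigenvalues below $\lambda$ increases.

On the other hand, the eigenvalues below $9$ converge as $r\to0$. The upper bounds follow by restriction. For the lower bounds, use a partition $\chi_1^2+\chi_2^2=1$ with gradients $O(1/|\log r|)$, where $\chi_1$ is supported in a fixed half-ball and $\chi_2$ vanishes near the mirror. The first part of a test function extends by reflection to $H^7$, whose spectrum starts at $9$. The second part is a function on $X$. Thus the total multiplicity of the three values drops, and finitely many mirrors give (b).
\end{proof}

Let $G$, $G'$ and $G^\sharp$ be the three Green functions. For an $O(2)$-invariant $u$ define
\[
\cD u=\Big(\tfrac14\Delta_{x'}u-\tfrac1{2(\alpha-4)}\Delta_{x''}u\Big)\Big|_{x'=0}.
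\]
Direct differentiation gives
\begin{equation}\label{D}
\cD_x|x-y|^{-2s}=\frac{s(s+1)(\alpha-2)}{\alpha-4}\,|y'|^2|x-y|^{-2s-4}.
\end{equation}
Here $|y'|^2$ is a density of weight $-2$, invariant under the M\"obius group of $S^{n-2}$. So $\cD$ is equivariant from weight $s$ to weight $s+2$.

Let $\nu$ be a measure on $M'$, and let $v$ be the lift of $G'\nu$ to $S^{n-2}$. Regard $P'v$ as a distribution on $S^n$. By \eqref{rep} and \eqref{bub}, $G\nu=G'\nu$ on $M'$, and
\begin{equation}\label{poi}
G\nu(x)=c\,|x'|^{\alpha-2}\int_{\R^{n-2}}v(y)\,|x-y|^{-2(n-2-s)}dy\qquad(x'\ne0).
\end{equation}
With $h=|x'|$, this function is annihilated by $\partial_h^2+\frac{3-\alpha}h\partial_h+\Delta_{x''}$. So $\cD G\nu=0$ wherever $G\nu$ is $C^2$. Suppose that $G\nu$ is $C^4$ near $z$, and equals $q_0+o(|x''|^4)$ on $M'$ for a quartic form $q_0$. Then the same equation gives $G\nu=q+o(|x|^4)$, where
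\begin{equation}\label{q}
q=q_0+\frac{|x'|^2\Delta q_0}{2(\alpha-4)}+\frac{|x'|^4\Delta^2q_0}{8(\alpha-4)(\alpha-6)} .
\end{equation}
Since $\cD_xG(x,y)$ is $O(2)$-invariant in $y$ and vanishes for $y\in M'$, we can write
\[
\cD_xG(x,y)=|y'|^2\cK(x,y),\qquad x\in M',\ y\in M_1,
\]
with $\cK$ smooth for $x\ne y$.

\begin{lemma}\label{pot}
There are distinct regular points $y_0,\dots,y_J\in M'\setminus\{z\}$ and masses $m_j>0$ such that $w_*=\sum m_jG(\cdot,y_j)$ has the following properties.
\begin{enumerate}
\item[(i)] $w_*>0$ away from $z$. At $z$, $w_*=q+o(|x|^4)$ with $q$ as in \eqref{q}, where $q_0$ and $\Delta q_0$ are positive definite.
\item[(ii)] For some $\cB\subset\{2,\dots,J\}$, the $3$-jets at $z$ of $G'(\cdot,y_j)$, $j\in\cB$, form a basis of the $3$-jets on $M'$.
\item[(iii)] $G(z,y_0)>0$ and $\sum_jm_j^{1+2/s}\cK(z,y_j)<0$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $S$ be the distribution on $S^{12}$ obtained by applying $P^\sharp$ to the lift of $G^\sharp(z,\cdot)$. Apply \eqref{rep} to the distribution $\psi\mapsto S(\cD\psi)$. By \eqref{D}, $\cK(z,\cdot)$ is a positive multiple of $G^\sharp(z,\cdot)$ on $M^\sharp$. Since $\delta>s+2$, Lemma \ref{nay} gives $w>0$ with $P^\sharp w\le0$. As $w(z)=\int G^\sharp(z,\cdot)P^\sharp w$, there is a regular point $y_1$ with $\cK(z,y_1)<0$.

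Take $y_0$ close to $z$, so that $G(z,y_0)>0$. Because $2s+4<n-2$, the derivatives of $G$ of order at most four are uniformly integrable over $M'$. So bounded densities on $M'$ have potentials in $C^4(M_1)$. Every smooth function on $M'$ is such a potential, so we can choose points satisfying (ii). Give all these points positive masses, with $m_1$ so dominant that (iii) holds, and call the resulting measure $\nu_0$. Choose a smooth $\nu_1$ such that $G'\nu_1$ and $G'\nu_0$ have the same $3$-jet at $z$.

The potential of $\nu=P'f$ satisfies (i), by \eqref{poi} and \eqref{q}. After multiplying $\nu_0$ and $\nu_1$ by a small constant, $\nu-\nu_1$ is positive and the potential of $\nu-\nu_1+\nu_0$ still satisfies (i). We now make two approximations. After each we restore the vanishing of the $3$-jet by a small change of the masses indexed by $\cB$.

First remove a small neighborhood of $z$ from $\nu-\nu_1$. This changes the potential little in $C^4$. Then approximate what remains weakly by finite sums of atoms at regular points, with largest atom tending to zero. The potentials converge smoothly near $z$. Elsewhere they stay positive, because $G$ is lower semicontinuous. The contribution of the new atoms to the sum in (iii) tends to zero, since $1+2/s>1$.
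\end{proof}

\section{A degenerate solution vanishing on a circle}

\begin{theorem}\label{deg}
There is a Kleinian group of $S^n$, commuting with $O(2)$ and with $s+2<\delta<6$, such that $P$ is invertible on $M=\Omega/\Gamma$ and $Pu_0=u_0^p$ has an $O(2)$-invariant solution $u_0\ge0$ with the following properties.
\begin{enumerate}
\item[(a)] The zero set of $u_0$ is the circle $\cZ=\{|x'|=1,\ x''=0\}$ in an equivariant chart $B_3$. The Hessian of $u_0$ normal to $\cZ$ is positive definite.
\item[(b)] The $O(2)$-invariant kernel of $P-pu_0^{p-1}$ is spanned by a function $\phi$ with $\phi=-1$ on $\cZ$ and $\int u_0^{p-2}\phi^3>0$.
\end{enumerate}
\end{theorem}

\begin{proof}
\emph{Step 1: the pieces.} Let $\Sigma$ be the quotient of $S^n$ by $(x',x'')\mapsto(x',-x'')$. Attach $\Sigma$ to $M_1$ at $y_0$. Attach a copy of $\R P^n$ at each of $y_1,\dots,y_J$, and two more copies to $\Sigma$. All ports are regular fixed points of $O(2)$, and their charts avoid $z$. We take $M=M_\e$. By \eqref{exp} and \eqref{inv}, for small $\e$ we have $s+2<\delta<6$ and $P_\e$ is invertible.

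Let $U_\tau$ be zero on $M_1$, the round solution on each $\R P^n$, and
\[
e^{s\tau}U(e^\tau x)=c|x|^{-s}\cosh^{-s}(\tau+\log|x|)\quad\text{on }\Sigma .
\]
The invariant kernel of $P-pU_\tau^{p-1}$ on $M_0$ is spanned by $Z_\tau=\partial_\tau U_\tau$. Put $m_e=\ell_e^sU_\tau(y_{\bar e})$. When $y_{\bar e}$ lies on an $\R P^n$, the mass $m_e$ is a free positive parameter. When $y_{\bar e}$ lies on $M_1$, it is zero.

Place the two ports of $\Sigma$ that lead to projective spaces at $|x|=1$ and $|x|=e^{-R}$. Choose their masses, depending on a parameter $t>0$, so that
\[
\sum_em_eZ_\tau(y_e)=\Phi(\tau,t):=\partial_\tau\big[\cosh^{-s}\tau+t\,(2e^{-R}\cosh(\tau-R))^{-s}\big].
\]
As $R\to\infty$, $\Phi$ converges smoothly to $se^{s\tau}(t-\vartheta(\tau))$, where $\vartheta=e^{-s\tau}\sinh\tau\cosh^{-s-1}\tau$. On $\tau>0$ we have $(\log\vartheta)''<0$, and $\vartheta$ has a maximum. So for a large fixed $R$ there is a point $(\tau_0,t_0)$, $t_0>0$, at which
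\begin{equation}\label{fold}
\Phi=\Phi_\tau=0,\qquad\Phi_{\tau\tau}>0,\qquad\Phi_t>0 .
\end{equation}
Choose the third port $\bar y_0$ of $\Sigma$ with $Z_{\tau_0}(\bar y_0)<0$. The base values of the parameters are $t=t_0$ and, at $\tau=\tau_0$, the masses of Lemma \ref{pot}. We let $\tau$, $t$ and $(m_j)_{j\in\cB}$ vary near their base values, and fix the remaining $\ell_e$.

\emph{Step 2: reduction.} Let $Y$ be the space of invariant densities $\gamma$ of weight $n-s$ on $M_0$, with norm $\sup\rho^{2s+1}|\gamma|$. Since $2s+1-\alpha<3$, the potential of $|\gamma|$ is $O(\rho^{-3}\|\gamma\|)$, and that of $1_\e|\gamma|$ is $O(\e^{-3/2}\|\gamma\|)$. For $\gamma$ in a bounded set put
\[
v=G\big(1_\e(U_\tau^p+\e^s\gamma)\big),\qquad u=Av=U_\tau+\e^sw .
\]
Then $v=U_\tau+o(1)$ uniformly. The parts of $\e^{-s}U_\tau^p$ and $\gamma$ in the removed balls have potentials $o(1)\rho^{-2s}$ on $M_\e$. Hence
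\begin{equation}\label{w}
w=G\gamma+\sum_em_e\chi_e|x|^{-2s}+o(1)\rho^{-2s}\quad\text{on }M_\e .
\end{equation}
By Lemma \ref{glue}, the equation
\begin{equation}\label{mult}
P_\e u-u_+^p=\e^s\mu\,U_\tau^{p-1}Z_\tau,\qquad\mu\in\R,
\end{equation}
is the restriction to $M_\e$ of an equation on $M_0$ of the form
\begin{equation}\label{red}
\gamma-pU_\tau^{p-1}G\gamma-\mu U_\tau^{p-1}Z_\tau=\sum_em_e\big(pU_\tau^{p-1}\chi_e|x|^{-2s}-\omega_e\big)+1_\e\mathcal R_\e(\tau,\gamma).
\end{equation}
The remainder $1_\e\mathcal R_\e$ tends to zero in $Y$, together with two derivatives in $(\tau,\gamma)$. Indeed, the errors in Lemma \ref{glue} and in \eqref{w} are linear in $(U_\tau^p,\gamma)$. The only other term is $\e^{-s}(u_+^p-U_\tau^p-pU_\tau^{p-1}\e^sw)$. On the spherical pieces $u$ is bounded above and below, and on $M_1$ we have $U_\tau=0$. As $p>2$, this term and its first two derivatives are $O(\e^s\rho^{-4s})=O(\e^{1/2}\rho^{-2s-1})$ on $M_\e$.

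The operator $\gamma\mapsto pU_\tau^{p-1}G\gamma$ is compact on $Y$. By the Fredholm alternative and the contraction principle, \eqref{red} has a unique solution $(\gamma,\mu)$ with $\int\gamma Z_\tau=0$ in a large fixed ball. As $\e\to0$ it converges, with two $\tau$-derivatives, to the solution with $\mathcal R_\e=0$. For fixed $\e$, uniqueness and the compactness of $G$ show that $\mu$, and $w$ near $z$, depend continuously on all the parameters.

Pair \eqref{red} with $Z_\tau$, and use $\int Z_\tau(pU_\tau^{p-1}\chi_e|x|^{-2s}-\omega_e)=Z_\tau(y_e)$. We get
\begin{equation}\label{mu}
\mu\to-c\,\Phi(\tau,t)\quad\text{with two $\tau$-derivatives},\qquad c>0 .
\end{equation}
On $M_1$ we have $\gamma\to-\sum m_j\omega_j$. Therefore
\begin{equation}\label{wM}
w=\sum_jm_jG(\cdot,y_j)+o(1)\rho^{-2s}\quad\text{on }M_1\cap M_\e ,
\end{equation}
and this may be differentiated in $\tau$. Since $\alpha>4$, the convergence holds in $C^4(\bar B)$ for a small fixed ball $B$ centered at $z$.

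\emph{Step 3: the next order at $z$.} We claim that, in $C^1(B\cap M')$,
\begin{equation}\label{Dw}
\e^{-2}\cD w\to c\sum_jm_j^{1+2/s}\cK(\cdot,y_j),\qquad c>0 .
\end{equation}
Let $T=P\tilde u$ on the sphere covering $M_1$. By \eqref{rep}, $\cD u(x)$ is the pairing on $M_1$ of $T$ with $|y'|^2\cK(x,y)$. Split this density using the cutoffs $\chi(y/\sqrt{\e_j})$ at the ports. On the outer part $T=u_+^p=O(\e^{sp}\rho^{-n-\alpha})$, and the density is $O(\rho^2)$ near the ports. So this part contributes $O(\e^{n/2+1})=o(\e^{s+2})$.

Transfer the part at $y_j$ to the sphere covering the attached piece. It becomes
\[
\e_j^{s+2}\,|y'|^2|y|^{-2s-4}\,\cK\big(x,\e_jy/|y|^2\big)\,\chi\big(\sqrt{\e_j}\,y/|y|^2\big).
\]
On that sphere $\tilde u\to U_\tau$ in $L^1$, by Lemma \ref{glue}, so $T\to U_\tau^p$ as distributions. By \eqref{mult}, $T$ is uniformly bounded on $\frac12\sqrt{\e_j}\le|y|\le1$. Hence this part contributes
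\[
\e_j^{s+2}\Big(\cK(x,y_j)\int U_\tau^p\,|y'|^2|y|^{-2s-4}dy+o(1)\Big).
\]
By inversion and scaling, the integral is a universal positive multiple of $U_\tau(0)^{1+2/s}$, where $0$ is the center of the chart. The same argument applies to $\nabla_x\cK$. This proves \eqref{Dw}.

\emph{Step 4: choice of the parameters.} By \eqref{fold} and \eqref{mu}, $\mu$ is strictly concave in $\tau$ near $\tau_0$. From now on $\tau$ is its maximum point. Consider the continuous map
\[
\big(t,(m_j)_{j\in\cB}\big)\mapsto\Big(\mu,\ \min_{\bar B}w,\ \big(\partial_{x''}^\nu w(z)\big)_{1\le|\nu|\le3}\Big).
\]
It converges uniformly as $\e\to0$. In the limit map, replace $\min w$ by $w(z)$. By \eqref{fold} and Lemma \ref{pot}(ii), the result is a local diffeomorphism vanishing at the base point. Where the last group of components vanishes, \eqref{q} gives $\min w=w(z)$, provided that $B$ and the parameter neighborhood are small. So the replacement does not change the zeros or the degree. Hence for small $\e$ the map has a zero, and this zero tends to the base point. We use these parameters. Then $\mu=\partial_\tau\mu=0$.

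By \eqref{Dw} and Lemma \ref{pot}(iii), the cubic Taylor polynomial of $w$ at $z$ is
\[
w(z)+\e^2|x'|^2\big(-\kappa+o(1)+O(|x''|)\big),\qquad\kappa>0 .
\]
Since $w\to w_*$ in $C^4(\bar B)$, we have $w-w(z)\ge c|x|^4-C\e^2|x|^2$ on $B$, and
\[
\e^{-4}\big(w(\e x)-w(z)\big)\to q(x)-\kappa|x'|^2\quad\text{in }C^2_{\rm loc}.
\]
By \eqref{q} and $\alpha>6$, the limit attains its minimum exactly on one circle $\{|x'|=r,\ x''=0\}$, with positive definite normal Hessian. So the minimum set of $w$ in $B$ is one such circle, up to a translation in $x''$, and the minimum value is $0$. On the rest of $M_1\cap M_\e$ we have $w>0$ by \eqref{wM}. On the other pieces $u>0$ by \eqref{w}. Thus $u_0=u$ is a solution, and it satisfies (a) after the chart is translated and dilated.

\emph{Step 5: the kernel.} Differentiating \eqref{mult} shows that $\phi=\partial_\tau u$ lies in the invariant kernel. By \eqref{inv}, any element of that kernel has the form $AG(1_\e\gamma)$. Extend $\gamma$ to the removed balls by solving $\gamma=pU_\tau^{p-1}G\gamma$ there, which is a contraction. Then $\gamma$ solves the linearization of \eqref{red}, so it is determined by $\int\gamma Z_\tau$. Hence the kernel is spanned by $\phi$.

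On $\cZ$, \eqref{wM} gives $\e^{-s}\phi\to\ell_0^sZ_{\tau_0}(\bar y_0)G(z,y_0)<0$. Differentiating \eqref{mult} twice and pairing with $\phi$ gives
\[
-p(p-1)\int u_0^{p-2}\phi^3=\e^s\,\partial_\tau^2\mu\int U_\tau^{p-1}Z_\tau\phi<0 .
\]
We fix a small $\e$ and multiply $\phi$ by a positive constant to get (b).
\end{proof}

\section{Noncompactness}

Now $M$, $u_0$ and $\phi$ are fixed as in Theorem \ref{deg}, and $G$ is the Green function of $M$. We use an $O(2)$-invariant metric which is Euclidean in the chart $B_3$. Let $d$ be the distance to $\cZ$, so that $u_0$ is comparable to $d^2$.

\begin{theorem}\label{ring}
For every large $N$, the equation $Pu=u^p$ has a positive solution on $M$ with
\[
\max u\ge N,\qquad \min u\le CN^{-6},\qquad \int u^{p+1}\ge cN .
\]
\end{theorem}

\begin{proof}
\emph{Step 1: the ansatz.} We work with functions invariant under the dihedral group generated by the rotation through $2\pi/N$ and by $x_2\mapsto-x_2$. The kernel of $P-pu_0^{p-1}$ is a finite-dimensional representation of $O(2)$. So for large $N$ its dihedrally invariant part is spanned by $\phi$.

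The parameters are $a,b>0$ and $\zeta\in\{x_2=0\}$, in a fixed compact set. Put
\[
\eta=N^{1-2s},\qquad\lambda^s=b\eta^2/N,\qquad R=\frac1{N\lambda},\qquad\xi=e_1+\sqrt\eta\,\zeta .
\]
Since $7\le2s<8$,
\begin{equation}\label{size}
N^{-7}\ll\eta\le N^{-6},\qquad N^{-8}\ll\lambda^2\ll\eta,\qquad N^2\ll R\ll N^3,\qquad R^{-2s}=b\lambda^s\eta .
\end{equation}
The other unknowns are a function $\psi$ on $M$ and a continuous function $f$ on $\R^n$, even in $y_2$, with
\begin{equation}\label{ball}
\|\psi\|_{C^2}\le N^{-7},\qquad\|f\|_*:=\sup\,(1+|y|)^{\alpha+1}|f|\le\eta^3 .
\end{equation}
All estimates below are uniform in these data.

Write $y=(x-\xi)/\lambda$. Let $F_0=\lambda^{s-n}(U^p+f)(y)1_{\{|y|<R\}}$ and $\chi_0=\chi(2y/R)$. Both are supported in the closure of $B^0=B(\xi,1/N)$. Let $F_j$, $\chi_j$ and $\xi_j$, $0\le j<N$, be the rotated copies of $F_0$, $\chi_0$ and $\xi$. Set
\[
v=u_0+a\eta\phi+\psi,\qquad W=\sum_jGF_j,\qquad u=v+W .
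\]
On $B^0$ put $h=u-IF_0$ and $\hat h(y)=\lambda^sh(x)$. Then $Pu=u_+^p$ follows from the two equations
\begin{align}
f-pU^{p-1}If&=\cE:=\chi_0(U+If+\hat h)_+^p-U^p-pU^{p-1}If,\label{in}\\
P\psi-pu_0^{p-1}\psi&=\cO:=\Big(1-\sum_j\chi_j\Big)u_+^p-u_0^p-pu_0^{p-1}(a\eta\phi+\psi).\label{out}
\end{align}
Indeed, \eqref{in} forces $U^p+f$ to be supported in $|y|\le R$, and then says that $F_0=\chi_0u_+^p$.

By \eqref{ball}, $|If|\le C\eta^3(1+|y|)^{-1}$. By \eqref{size} this is at most $C(N/R)U$ for $|y|\le2R$. Also $\int_{|y|<R}|f|\le CN/R$. Therefore
\begin{equation}\label{F}
\int F_j=(\m+o(1))\lambda^s,\qquad IF_j=(\m+o(1))\lambda^s(\lambda^2+|x-\xi_j|^2)^{-s}
\end{equation}
uniformly, and the same holds for $|F_j|$. The smooth part of $G$ contributes $O(\eta^2)$ to $W$ and to its derivatives. On $B^0$ we have $|\nabla^i\sum_{j\ne0}IF_j|\le C\eta N^i$. Let $Q$ be half the Hessian form of $u_0$ at $e_1$, restricted to $\{x_2=0\}$. Summing \eqref{F} over the ring, we obtain
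\begin{equation}\label{h}
\begin{gathered}
h(\xi)=\eta\big(Q(\zeta)-a+c_1b+o(1)\big),\qquad c_1=2\m(2\pi)^{-2s}\sum_{j\ge1}j^{-2s},\\
\nabla h(\xi)=\sqrt\eta\,\big(\nabla Q(\zeta)+o(1)\big),\qquad|\nabla^2h|\le C\ \text{ on }B^0 .
\end{gathered}
\end{equation}

\emph{Step 2: the inner equation.} By \eqref{h} and \eqref{size}, $|\hat h|\le C\lambda^s\min\{\eta(1+|y|)^2,N^{-2}\}$. Write $\cE=\chi_0pU^{p-1}\hat h+\cE'$. Then
\[
|\cE'|\le C1_{\{|y|>R/2\}}\big(U^p+U^{p-1}|If|\big)+C1_{\{|y|<R\}}\big(U^{p-2}(|If|+|\hat h|)^2+|\hat h|^p\big).
\]
Recall that $sp=s+\alpha$, that $2p+\alpha>11$, and that $U^{p-1}$ decays like $|y|^{-2\alpha}$. We have $\|1_{\{|y|<R\}}|\hat h|^p\|_*\le C\lambda^sN^{-2p-\alpha}R$ and $U^{p-2}\hat h^2\le U^{p-1}|\hat h|+|\hat h|^p$. With \eqref{size}, these bounds give
\begin{equation}\label{E}
\|\cE\|_*\le C\lambda^s\eta\le C\eta^3/N .
\end{equation}
Since $n-2\alpha<2$ and $\lambda^s\le CN^{-13}$, we also have
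\[
\int|\cE'|U\le C\big(R^{-n}+\eta^3R^{-\alpha}+R^2\lambda^{2s}N^{-4}+R^\alpha(\lambda^sN^{-2})^p\big)\le C\lambda^sN^{-11}\le C\lambda^{s+2}.
\]
Now expand $h$ at $\xi$. Use that $\chi_0$ is radial, that $p\int U^{p-1}Z_0=-s\m$, and that $p\int U^{p-1}y_iZ_i=-\m$. The quadratic remainder contributes $O(\lambda^{s+2})$. As $\lambda^2\ll\eta$, we find
\begin{equation}\label{EZ}
\begin{aligned}
\int\cE Z_0&=-s\m\lambda^s\eta\,\big(Q(\zeta)-a+c_1b+o(1)\big),\\
\int\cE Z_i&=-\m\lambda^{s+1}\sqrt\eta\,\big(\partial_iQ(\zeta)+o(1)\big),\qquad i\ne0,2 .
\end{aligned}
\end{equation}

\emph{Step 3: the outer equation.} On the support of $1-\sum\chi_j$, \eqref{F} gives
\[
|W|\le C\eta^2(d+1/N)^{1-2s}\le C\eta .
\]
Since $u_0^{p-1}\le Cd^3$ and $2s-1<7$, Taylor's formula yields
\[
|\cO|\le C\eta^2(d+1/N)^{-4}+CN^{-5}1_{\{d<2/N\}} .
\]
The circle has codimension at least $13$. Hence
\begin{equation}\label{O}
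\|\cO\|_{L^4}\le CN^{-8},
\end{equation}
and the second term of the bound is $O(N^{-18})=o(\eta^2)$ in $L^1$. Let $\sigma$ be the uniform probability measure on $\cZ$. Away from $\cZ$,
\[
\eta^{-2}\cO=\tfrac12p(p-1)a^2u_0^{p-2}\phi^2+\m b\,pu_0^{p-1}G\sigma+o(1).
\]
Moreover $\int pu_0^{p-1}\phi\,G\sigma=\int\phi\,d\sigma=-1$. By dominated convergence,
\begin{equation}\label{Ophi}
\int\cO\phi=\eta^2\big(c_2a^2-\m b+o(1)\big),\qquad c_2=\tfrac12p(p-1)\int u_0^{p-2}\phi^3>0 .
\end{equation}

\emph{Step 4: a fixed point.} The map
\[
\Psi(a,b,\zeta)=\big(c_2a^2-\m b,\ Q(\zeta)-a+c_1b,\ \nabla Q(\zeta)\big)
\]
has a nondegenerate zero $\omega_0=(a_0,b_0,0)$ with $a_0,b_0>0$. Let $\omega=(a,b,\zeta)$ range over a small closed ball about $\omega_0$. Normalize the integrals in \eqref{Ophi} and \eqref{EZ} so that they form a vector $\Psi_N=\Psi+o(1)$.

The operator $f\mapsto pU^{p-1}If$ is compact for $\|\cdot\|_*$. So the left side of \eqref{in} has a bounded right inverse on the functions annihilated by the $Z_i$. Since $\alpha-2>n/4$, the left side of \eqref{out} has a compact right inverse from $L^4$ to $C^2$ on the dihedrally invariant functions annihilated by $\phi$. Both inverses are bounded independently of $N$.

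Define a map of $(f,\psi,\omega)$ as follows. Project $\cE$ and $\cO$ onto these two subspaces and apply the right inverses. Replace $\omega$ by $\omega-D\Psi(\omega_0)^{-1}\Psi_N$. For fixed $N$ this map is continuous and compact. By \eqref{E} and \eqref{O}, for large $N$ it preserves \eqref{ball} and the ball of parameters. Schauder's theorem gives a fixed point. There $\Psi_N=0$, so the projections act trivially and \eqref{in} and \eqref{out} hold. Also $\omega\to\omega_0$ as $N\to\infty$.

\emph{Step 5: positivity.} By \eqref{F}, $W\ge-C\eta^2$. So $u\ge cd^2-C\eta$, which is positive unless $d\le C\sqrt\eta$. A point with $d\le C\sqrt\eta$ lies within $(1+o(1))\pi/N$ of some $\xi_j$. At such a point, that bubble alone gives
\[
u\ge\eta\big(-a+\m b\pi^{-2s}+o(1)\big)=\m b\eta(2\pi)^{-2s}\Big(2^{2s}-2\sum_{j\ge1}j^{-2s}+o(1)\Big)>0 .
\]
So $u$ is a positive solution, and it is smooth by elliptic regularity. Midway between two bubbles $u\le C\eta$. On each of the $N$ balls $B(\xi_j,\lambda)$ we have $u\ge c\lambda^{-s}$. The three bounds follow.
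\end{proof}

\begin{proof}[Proof of Theorem \ref{B}]
By Selberg's lemma, the group of Theorem \ref{deg} has a torsion-free subgroup $\Gamma'$ of finite index. It has the same exponent $\delta<6\le\frac{n-2}2$. So $\Omega/\Gamma'$ is a closed connected LCF manifold with positive Yamabe constant and infinite fundamental group. The solutions of Theorem \ref{ring} lift to it, and fixed multiples of the lifts solve \eqref{eq}.
\end{proof}

\end{document}
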